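\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\la}{^{\mathrm{l}}}
\newcommand{\ra}{^{\mathrm{r}}}
\newcommand{\fin}{\hfill $\Box$\medskip}

\begin{document}

\title{\textbf{Smooth and proper dg-algebras\\ with arbitrary support}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
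We show that a smooth and proper dg-algebra can vanish at the generic point of its base
without being zero. Over any $\QQ$-algebra, and more generally after inverting one fixed
integer, every closed subset defined by finitely many equations is the support of such a
dg-algebra. In particular there are smooth and proper dg-algebras over $\ZZ$ whose cohomology
is finite and nonzero. We also construct a smooth projective family over the affine line with
an exceptional collection that is full on every fibre but one. Thus the nontriviality of a
semi-orthogonal decomposition is not an open condition in families.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a commutative ring and $B$ a smooth and proper $R$-dg-algebra. Its \emph{support} is
the set of points $x\in\Spec R$ such that $B\otimes^{\mathbb{L}}_R k(x)\neq 0$. If $B$ is the
endomorphism dg-algebra of a generator on a smooth and proper $R$-scheme, the support is the image
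of that scheme. It is closed by properness and open by smoothness. For a general $B$ it is still
closed, because $B$ is a perfect complex. This paper asks whether it is open. In terms of the moduli
stack of smooth and proper dg-algebras proposed by To\"en in \cite{to1}, the question is whether
the zero algebra forms a connected component. Our first result is that smoothness puts no
restriction at all on the support.

\begin{thm}[see Thm. \ref{t1} and Cor. \ref{c1}]\label{ti1}
There is an integer $N\geq 1$ with the following property. For every commutative
$\ZZ[1/N]$-algebra $R$ and every finitely generated ideal $\mathfrak{a}\subset R$, there is a smooth
and proper $R$-dg-algebra with support $V(\mathfrak{a})$.
\end{thm}

The support of any perfect complex has this form, so the theorem determines all possible supports.
Our second result shows that the phenomenon already occurs inside derived categories of smooth
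projective families. By a \emph{tower} over $R$ we mean a scheme obtained from $\Spec R$ by
repeatedly passing to the projective bundle of a vector bundle.

\begin{thm}[see \S\ref{geom}]\label{ti2}
For a suitable $N$, there are a tower $\XX$ over $\ZZ[1/N][t]$ and a relative exceptional collection
in $\Perf(\XX)$ which is full on the fibre over a point $x$ if and only if $t(x)\neq0$.
\end{thm}

Substituting a prime number for $t$ gives the following statement.

\begin{cor}\label{ci}
Let $p$ be a prime not dividing $N$.
\begin{enumerate}
\item There is a smooth and proper dg-algebra over $\ZZ$ whose total cohomology is a nonzero finite
$p$-group.
\item There is a smooth projective scheme over $\ZZ[1/N]$ with a relative exceptional collection which
is full over $\QQ$ and modulo every prime not dividing $pN$, but is not full modulo $p$.
\end{enumerate}
\end{cor}

Fullness of an exceptional collection is known to be an open condition (see \cite{hu}), and Theorem
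\ref{ti2} says that it is not a closed one. Belmans, Okawa and Ricolfi \cite{bor} proved that the
semi-orthogonal decompositions of a smooth projective family form an algebraic space which is \'etale
over the base. The openness of the locus of nontrivial decompositions in this space is the conjectural
ingredient of the approach to indecomposability in \cite{bbor}. Theorem \ref{ti2} disproves this
openness, already over $\mathbb{C}$: the decomposition given by the collection and its orthogonal is
nontrivial exactly at $t=0$.

The category which appears on the special fibre is a phantom. The first phantoms over a field were
found in \cite{bbks,go}, and we use the one found by Krah \cite{kr} as a starting point. Our other
tools are the gluing of dg-categories, developed in \cite{kl,ls,or}, and Thomason's theorem on dense
subcategories \cite{th}. The idea of applying that theorem to bimodules, with the class of the diagonal
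as the obstruction, is due to Efimov \cite{ef}. The passage to projective families adapts an argument
of Orlov \cite{or}.

Here is the idea of the proof. We work over $\QQ[t]$ and look for a fully faithful functor between
smooth and proper categories which becomes an equivalence after inverting $t$ and is not an
equivalence. The orthogonal of its image is then the category we want. It is not hard to find an
endofunctor $\Phi$ of a phantom $E$ which is generically the identity and whose image is orthogonal
to many torsion objects (Lem. \ref{l6}). But $\Phi$ is not known to be fully faithful. We correct it
by gluing $\ell$ further copies of $E$ to its target, in which the corrected functor takes only
torsion values (Prop. \ref{p1}). These new copies survive on the generic fibre, so they must be
filled with copies of $\Phi$, which need correcting in their turn.

The main point is that this regress can be closed. A correction occupies only the subcategory
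generated by one torsion object, and we have infinitely many such objects, orthogonal to one another
and to the image of $\Phi$. The same $\ell$ copies of $E$ can therefore correct any number of functors
at once, while carrying their own copies of $\Phi$. We take two groups of $\ell$ copies and let each
group correct the other (\S\ref{proof}).

We end with some remarks on moduli. Theorem \ref{ti1} shows that in characteristic zero every smooth
and proper dg-algebra degenerates, in a smooth and proper family which is constant away from one point,
to a dg-algebra of a different Morita class (Cor. \ref{c2}). Also, the algebras of Corollary
\ref{ci}(1) are all obtained by base change from a single one, so the boundedness conditions of
\cite{to1} do not exclude them for large $p$. Two questions are not settled here. Our $N$ is not
explicit, and we do not know whether it can be taken to be $1$. We also do not decide whether
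indecomposability of the derived category passes from the generic fibre of a smooth projective family
to its special fibres, since the fibres in Theorem \ref{ti2} are all decomposable.

\bigskip

\noindent\textbf{Conventions and notation.}
A \emph{category} over $R$ is a small, idempotent complete, stable $R$-linear $\infty$-category, or
equivalently an $R$-dg-category up to Morita equivalence. Functors are exact and $R$-linear.
All $\Hom$'s are complexes, and all tensor products and limits are derived. We write $F\la$ and $F\ra$
for the left and right adjoints of a functor $F$, and $\langle Z\rangle$ for the thick subcategory
generated by an object $Z$. The notation $X\perp Y$ means $\Hom(X,Y)=\Hom(Y,X)=0$. In a
semi-orthogonal decomposition $\langle C_1,\dots,C_r\rangle$ we have $\Hom(C_j,C_i)=0$ for $j>i$.
An exceptional collection over $R$ is a semi-orthogonal sequence of objects $X$ with
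$R\simeq\Hom(X,X)$.

\section{Saturated categories}

\subsection{Smoothness and properness}

An $R$-dg-algebra $B$ is \emph{proper} if it is perfect over $R$, and \emph{smooth} if it is perfect over
$B\otimes_R B^{op}$. A category is \emph{saturated} if it is equivalent to $\Perf(B)$ with $B$ smooth and
proper. We use the following standard facts (see \cite[\S2]{tv}, \cite[Thm. 3.24]{ls},
\cite[\S4]{kl} and \cite[\S\S3--4]{pe}).

\begin{itemize}
\item[(S1)] If $A$ is saturated and $C$ is any category, then $\Fun(A,C)\simeq A^{op}\otimes_R C$. It is
generated as a thick subcategory by the functors $\Hom(a,-)\otimes c$, for $a\in A$ and $c\in C$.

\item[(S2)] A functor between saturated categories has both adjoints. If $C_1,\dots,C_r$ is a
semi-orthogonal sequence of saturated subcategories of a saturated category $C$, then
$C=\langle C_1,\dots,C_r,T\rangle$, where $T$ consists of the $X$ with $\Hom(X,C_i)=0$ for all $i$.
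The category $T$ is saturated. Mutations permute the components up to equivalence.

\item[(S3)] A category with perfect $\Hom$ complexes and a semi-orthogonal decomposition into saturated
categories is saturated. A category $\langle C_1,C_2\rangle$ is determined by $C_1$, $C_2$ and the
bimodule $\Hom(c_1,c_2)$, and every bimodule occurs.

\item[(S4)] Saturated categories and semi-orthogonal decompositions are preserved by base change and
tensor products. For $\XX$ smooth and projective over $R$, the category $\Perf(\XX)$ is saturated.
\end{itemize}

\subsection{Torsion objects}

From now on, unless otherwise stated, $R=\QQ[t]$.

An object $X$ of a category $C$ is \emph{torsion} if $t^n\id_X$ is null-homotopic for some $n$. Torsion
objects form a thick subcategory. The Verdier quotient $C[1/t]$ by this subcategory has morphisms
$\Hom(X,Y)[1/t]$. We write $X\sim Y$ if $X$ and $Y$ are isomorphic in $C[1/t]$. After clearing
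denominators, this is the same as the existence of a morphism $X\to Y$ with torsion cone. By (S1), a
functor with saturated source is a torsion object of the functor category if and only if its values
are torsion.

We note that if $Q$ is a nonzero torsion perfect complex over $R$, then $\langle Q\rangle$ contains
every $R/t^n$. Indeed, $Q\otimes R/t$ is a nonzero sum of shifts of $R/t$.

\subsection{Phantoms}

\begin{df}
A saturated category $A$ is a \emph{phantom} if the class of $\id_A$ in $K_0(\Fun(A,A))$ is zero.
\end{df}

These are the universal phantoms of \cite{go}. The property passes to opposites, to base changes, and
to tensor products with any saturated category.

\begin{lem}\label{l1}
Let $A$ be a phantom and $C$ any category. A strictly full triangulated subcategory of $\Fun(A,C)$
which generates it as a thick subcategory is equal to it.
\end{lem}

\textit{Proof.} For $H\in\Fun(A,C)$, composition with $H$ is an exact functor
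$\Fun(A,A)\to\Fun(A,C)$ sending $\id_A$ to $H$. Hence $K_0(\Fun(A,C))=0$. By \cite[Thm. 2.1]{th},
the strictly full dense triangulated subcategories of a small triangulated category are in bijection
with the subgroups of its $K_0$. \fin

\begin{lem}\label{l2}
There is a smooth projective surface $S$ over $\QQ$ with a full exceptional collection and a
decomposition $\Perf(S)=\langle P,P'\rangle$, where $P$ is a nonzero phantom and $P'$ has a full
exceptional collection.
\end{lem}

\textit{Proof.} Krah \cite{kr} gives $13$ divisor classes on the blow-up of $\PP^2_{\mathbb{C}}$ in ten
general points whose line bundles form an exceptional collection that is not full. In the irreducible
$\QQ$-variety of ordered configurations of ten points, the locus where these line bundles form an
exceptional collection is open and nonempty. Over this locus their orthogonal is a family of saturated
categories. Its support is closed and dense, so it is the whole locus. Choose a rational point, and let
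$S$ be the corresponding blow-up, $P'$ the category generated by the collection and $P$ its right
orthogonal.

The surface $S$ has a full exceptional collection, also of length $13$. Thus $K_0(P)=0$, and the class of
an endofunctor of $\Perf(S)$ is determined by its action on $K_0(S)$. The projector onto $P$ therefore
has class zero. Restricting to $P$ and projecting to $P$ gives $[\id_P]=0$. \fin

\subsection{Gluings}\label{glue}

Let $E$ be a saturated category and $I$ a nonempty finite totally ordered set.

\begin{df}
A \emph{gluing of copies of $E$ indexed by $I$} is a category $D$ with perfect $\Hom$ complexes,
together with a functor $p:D\to E^I$, $X\mapsto (X_i)$, and a section $s$ of $p$, such that the complex
$$N_D(X,Y):=\fib\Big(\Hom_D(X,Y)\longrightarrow\prod_{i\in I}\Hom_E(X_i,Y_i)\Big)$$
vanishes whenever there is an $i\in I$ with $X_j=0$ for all $j<i$ and $Y_j=0$ for all $j>i$.
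\end{df}

We call the $X_i$ the \emph{components} of $X$, and write $s_i:E\to D$ for the restriction of $s$ to
the $i$-th factor.

\begin{lem}\label{l3}
The functors $s_i$ are fully faithful, and every $X\in D$ is an iterated extension of the objects
$s_i(X_i)$. The subcategories $s_i(E)$ form a semi-orthogonal decomposition, and $D$ is saturated.
\end{lem}

\textit{Proof.} Full faithfulness and semi-orthogonality follow from the condition on $N_D$. If all
components of $X$ vanish, then $\Hom(X,X)=N_D(X,X)=0$. Otherwise let $i$ be the least index with
$X_i\neq0$. Then $\Hom(X,s_iX_i)\simeq\Hom(X_i,X_i)$, and the identity gives a morphism
$X\to s_iX_i$. Its fibre has $i$-th component zero and the same other components as $X$. We conclude by
induction and (S3). \fin

The following operations produce new gluings from old ones.

\begin{itemize}
\item We may compose $p$ with an autoequivalence of $E$ acting on all components, and modify $s$
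accordingly. The opposite of a gluing of copies of $E$ is a gluing of copies of $E^{op}$, for the
reversed order.

\item \emph{Extra indices.} If $I\subset I'$, then $D\times E^{I'\setminus I}$ is a gluing indexed by
$I'$, whose complex $N$ is that of $D$.

\item \emph{Comma categories.} Let $D_1,D_2$ be gluings indexed by $I_1,I_2$, and let
$\Lambda_1:D_1\to C$ and $\Lambda_2:D_2\to C$ be functors to a saturated category. Let
$(\Lambda_1\downarrow\Lambda_2)$ be the category of triples $X=(X',X'',m)$ with $X'\in D_1$,
$X''\in D_2$ and $m:\Lambda_1X'\to\Lambda_2X''$. Its morphisms are
$$\Hom(X,Y)=\Hom(X',Y')\times_{\Hom(\Lambda_1X',\Lambda_2Y'')}\Hom(X'',Y''),$$
so there is a fibre sequence
\begin{equation}\label{e1}
N(X,Y)\longrightarrow N_{D_1}(X',Y')\oplus N_{D_2}(X'',Y'')\longrightarrow\Hom(\Lambda_1X',\Lambda_2Y'').
\end{equation}
Hence $(\Lambda_1\downarrow\Lambda_2)$ is a gluing indexed by $I_1$ followed by $I_2$. The section is
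obtained by taking $m=0$.

\item \emph{Fibre products.} If $D^1,\dots,D^r$ are gluings indexed by the same $I$, so is their fibre
product $W$ over $E^I$, and
\begin{equation}\label{e2}
N_W=N_{D^1}\oplus\dots\oplus N_{D^r}.
\end{equation}
\end{itemize}

\section{Making a functor fully faithful}

In this section $E$ is a phantom over $R$, and $Z\in E$ is a nonzero torsion object. All gluings are
gluings of copies of $E$.

\subsection{Factoring torsion functors}

An object $X$ of a gluing is called \emph{negligible} if $\Hom(X_i,Z)=0$ for all $i$.

\begin{lem}\label{l4}
Let $\mathcal{B}$ be a thick subcategory of a saturated category, consisting of torsion objects. Every
functor $H:E\to\mathcal{B}$ is isomorphic to a composite
$$E\stackrel{G}{\longrightarrow}C\stackrel{\Lambda}{\longrightarrow}\mathcal{B},$$
where $C$ is a gluing and the following conditions hold.
\begin{enumerate}
\item All components of the objects $Ga$ lie in $\langle Z\rangle$.
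\item If $X\in C$ is negligible, then $\Lambda X=0$, and $N_C(X,Y)=N_C(Y,X)=0$ for all $Y$.
\end{enumerate}
\end{lem}

\textit{Proof.} Let $\mathcal{S}\subset\Fun(E,\mathcal{B})$ consist of the functors with such a
factorization. It is stable under isomorphisms and shifts. It is also stable under cones. Indeed, given
$u:\Lambda_1G_1\to\Lambda_2G_2$, put
$$C=(\Lambda_1\downarrow\Lambda_2),\qquad Ga=(G_1a,G_2a,u_a),\qquad
\Lambda(X',X'',m)=\operatorname{cone}(m).$$
Then $\Lambda G$ is the cone of $u$, and condition 2 follows from (\ref{e1}).

For $a_0\in E$ and $b\in\mathcal{B}$, take $C=E$ with a single index, and put
$$Ga=\Hom(a_0,a)\otimes Z,\qquad \Lambda X=\Hom(X,Z)^{\vee}\otimes b.$$
This shows that $\mathcal{S}$ contains $\Hom(a_0,-)\otimes Q\otimes b$, where $Q=\Hom(Z,Z)^\vee$ is a
nonzero torsion perfect complex. Now $\langle Q\rangle$ contains $R/t^n$, and $b$ is a direct summand of
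$R/t^n\otimes b$ for large $n$. By (S1), $\mathcal{S}$ generates $\Fun(E,\mathcal{B})$ as a thick
subcategory, and Lemma \ref{l1} applies. \fin

\subsection{The correction}

\begin{prop}\label{p1}
Let $\Phi:E\to E$ be a functor with $\Phi\sim\id$. There are a gluing $D$ indexed by
$\{0<1<\dots<\ell\}$ and a fully faithful functor $\Psi:E\to D$ with the following properties.
\begin{enumerate}
\item[(a)] $(\Psi a)_0\simeq\Phi a$, and $(\Psi a)_i\in\langle Z\rangle$ for $i\geq1$.
\item[(b)] $N_D(X,Y)=0$ if $\Hom(X_0,\Phi a)=0$ for all $a$ and $\Hom(X_i,Z)=0$ for all $i\geq1$.
\item[(c)] $N_D(X,Y)=0$ if $Y_i\perp Z$ for all $i\geq1$.
\end{enumerate}
\end{prop}

\textit{Proof.} We first give $\Phi$ a left inverse, and then make it fully faithful.

\medskip
\emph{Step 1.} Passing to left adjoints is $R$-linear, so $\Phi\la\sim\id$. Hence there is a morphism
$\id\to\Phi\la\Phi$ whose cone $H$ is torsion. Factor $H\simeq\Lambda_1G_1$ through a gluing $C_1$ by
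Lemma \ref{l4}, with $\mathcal{B}$ the category of torsion objects of $E$. Put
$E'=(\Phi\la\downarrow\Lambda_1)$, and give the index $0$ to the source of $\Phi\la$. Define
$F:E\to E'$ and $\Pi:E'\to E$ by
$$Fa=(\Phi a,\;G_1a,\;\Phi\la\Phi a\to Ha),\qquad \Pi(X',X'',m)=\fib(m).$$
Then $\Pi F\simeq\id$. By adjunction we get a morphism $\gamma:F\to\Pi\ra$. Let $K:E\to E'$ be its fibre.

The values of $K$ are torsion. To see this, note that $\Hom(X,Ka)$ is the fibre of the top map in the
commutative square
$$\begin{array}{ccc}
\Hom(X,Fa)&\longrightarrow&\Hom(\Pi X,\Pi Fa)\\
\downarrow&&\downarrow\\
\Hom(\Phi\la X_0,\Phi\la\Phi a)&\longrightarrow&\Hom(\Pi X,\Phi\la\Phi a).
\end{array}$$
The left map becomes invertible after inverting $t$, because $G_1a$ is torsion and $\Phi\la\sim\id$.
So do the right and bottom maps, because $\Lambda_1$ has torsion values. Thus $\Hom(X,Ka)[1/t]=0$ for all
$X$.

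Let $\mathcal{L}$ be the class of objects $X\in E'$ such that $\Phi\la X_0=0$ and $\Hom(X_i,Z)=0$ for
$i\neq0$. For $X\in\mathcal{L}$ we have $\Pi X=0$, and $N_{E'}(X,-)=0$ by (\ref{e1}). Hence
$\Hom(X,\Pi\ra a)=\Hom(X,Fa)=0$. So $\Pi\ra$, $F$ and $K$ take values in
$$\mathcal{L}^{\perp}=\{Y\in E'\mid\Hom(X,Y)=0\text{ for all }X\in\mathcal{L}\}.$$

\medskip
\emph{Step 2.} Apply Lemma \ref{l4} to $K$, with $\mathcal{B}$ the category of torsion objects of
$\mathcal{L}^\perp$. We get $K\simeq\Lambda G$ with $G:E\to C_2$ and $\Lambda:C_2\to\mathcal{L}^\perp$.
Define $\Theta:C_2\to E'$ as the pushout of
$$FG\ra\longleftarrow KG\ra\simeq\Lambda GG\ra\longrightarrow\Lambda,$$
where the right arrow is the counit. It lies in a cofibre sequence
\begin{equation}\label{e3}
\Lambda\longrightarrow\Theta\longrightarrow\Pi\ra G\ra.
\end{equation}
Let $u:\id\to G\ra G$ be the unit, and let $\mu$ be the composite $F\to FG\ra G\to\Theta G$. We have a
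morphism of cofibre sequences
\begin{equation}\label{e4}
\begin{array}{ccccc}
K&\longrightarrow&F&\stackrel{\gamma}{\longrightarrow}&\Pi\ra\\
\downarrow&&\ \ \downarrow{\scriptstyle\mu}&&\quad\ \downarrow{\scriptstyle\Pi\ra u}\\
\Lambda G&\longrightarrow&\Theta G&\longrightarrow&\Pi\ra G\ra G.
\end{array}
\end{equation}
Its left arrow is invertible by the triangle identity, so its right square is cartesian. Put
$$D=(\id_{E'}\downarrow\Theta),\qquad\Psi a=(Fa,Ga,\mu_a).$$
By definition
$$\Hom(\Psi a,\Psi b)=\Hom(Fa,Fb)\times_{\Hom(Fa,\Theta Gb)}\Hom(Ga,Gb).$$
Pasting this cartesian square with the one obtained from (\ref{e4}) gives
$$\Hom(\Psi a,\Psi b)\simeq\Hom(Fa,\Pi\ra b)\times_{\Hom(Fa,\Pi\ra G\ra Gb)}\Hom(Ga,Gb).$$
The map from $\Hom(Ga,Gb)$ sends $g$ to $\Pi\ra G\ra(g)\circ\Pi\ra(u_a)\circ\gamma_a$. This is the
adjunction isomorphism
$$\Hom(Ga,Gb)\simeq\Hom(a,G\ra Gb)\simeq\Hom(\Pi Fa,G\ra Gb)\simeq\Hom(Fa,\Pi\ra G\ra Gb).$$
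Therefore the projection $\Hom(\Psi a,\Psi b)\to\Hom(Fa,\Pi\ra b)\simeq\Hom(a,b)$ is an isomorphism. It
is induced by the functor $D\to E'\stackrel{\Pi}{\to}E$, which is left inverse to $\Psi$. So $\Psi$ is
fully faithful.

\medskip
\emph{Step 3.} Property (a) holds by construction. For $X\in D$, write $X'$, $X^{(1)}$ and $X^{(2)}$ for
its images in $E'$, $C_1$ and $C_2$. By two applications of (\ref{e1}), $N_D(X,Y)$ is an iterated
extension of shifts of the four complexes
$$N_{C_1}(X^{(1)},Y^{(1)}),\quad N_{C_2}(X^{(2)},Y^{(2)}),\quad
\Hom(\Phi\la X_0,\Lambda_1Y^{(1)}),\quad\Hom(X',\Theta Y^{(2)}).$$

In case (b), $X^{(1)}$ and $X^{(2)}$ are negligible and $\Phi\la X_0=0$, so the first three vanish. The
fourth vanishes because $X'\in\mathcal{L}$ and, by (\ref{e3}), $\Theta$ takes values in
$\mathcal{L}^\perp$.

In case (c), $Y^{(1)}$ and $Y^{(2)}$ are negligible, so the first three vanish and $\Lambda Y^{(2)}=0$.
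Moreover $\Hom(Ga,Y^{(2)})\simeq\prod_i\Hom((Ga)_i,Y_i)=0$ for all $a$, so $G\ra Y^{(2)}=0$. By
(\ref{e3}), $\Theta Y^{(2)}=0$. \fin

\section{The support theorem}

We can now state the result from which the theorems of the introduction follow.

\begin{thm}\label{t1}
There is a nonzero saturated category $T$ over $\QQ[t]$ all of whose objects are torsion.
\end{thm}

We give two consequences before the proof.

\begin{cor}\label{c1}
Theorem \ref{ti1} and Corollary \ref{ci}(1) hold.
\end{cor}

\textit{Proof.} Write $T=\Perf(B_{\QQ})$. By \cite{to2}, a smooth and proper dg-algebra over a filtered
colimit of commutative rings is the base change of a smooth and proper dg-algebra over one of them. So
$B_\QQ$ comes from a smooth and proper $B$ over some $\ZZ[1/N][t]$. After enlarging $N$, a power of $t$
is zero in $H^0(B)$. The support of $B$ is then a closed subset of $V(t)\simeq\Spec\ZZ[1/N]$. It contains
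the generic point, so it equals $V(t)$.

If $R$ is a $\ZZ[1/N]$-algebra and $f\in R$, the base change $B_f$ along $t\mapsto f$ has support $V(f)$.
Hence $B_{f_1}\otimes_R\dots\otimes_RB_{f_r}$ has support $V(f_1,\dots,f_r)$.

For $R=\ZZ[1/N]$ and $f=p$, the cohomology of $B_p$ is a nonzero finite $p$-group, so $B_p$ is proper over
$\ZZ$. It is smooth over $\ZZ$ because
$B_p\otimes_{\ZZ}B_p^{op}\simeq B_p\otimes_{\ZZ[1/N]}B_p^{op}$. \fin

\begin{cor}\label{c2}
Let $A$ be a smooth and proper dg-algebra over a field $k$ in which $N$ is invertible. There is a smooth
and proper $k[t]$-dg-algebra which is quasi-isomorphic to $A\otimes_kk[t^{\pm1}]$ after inverting $t$, and
whose fibre at $t=0$ is not Morita equivalent to $A$.
\end{cor}

\textit{Proof.} Take $(A\otimes_kk[t])\times B$, where $B$ is smooth and proper over $k[t]$ with support
$V(t)$. If $B_0$ is the fibre of $B$ at $0$, then $HH^0(A\times B_0)=HH^0(A)\times HH^0(B_0)$. Both factors
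are finite dimensional and the second is nonzero. \fin

\subsection{A generic identity with a large orthogonal}

Let $\kappa$ be the perfect complex $R/t$. Let $E_0=(\id\downarrow-\otimes\kappa)$ be the category of
triples $(M_1,M_2,m)$ with $M_1,M_2\in\Perf(R)$ and $m:M_1\to M_2\otimes\kappa$. It has the full
exceptional collection $(R,0,0)$, $(0,R,0)$. Consider the object $U=(R,R,1)$, where $1:R\to\kappa$ is the
projection.

\begin{lem}\label{l5}
The category $E_0$ is generated as a thick subcategory by $U$ and the torsion objects. It contains nonzero
torsion objects $Z$ and $Z'$ with $\Hom(U,Z)=\Hom(Z',U)=0$.
\end{lem}

\textit{Proof.} Since $t$ is zero in $\kappa$, the pair $(1,t)$ defines a morphism
$U\to(R,0,0)\oplus(0,R,0)$. Its cone is torsion, which proves the first statement.

The complex $\Hom(U,(M_1,M_2,m))$ is the fibre of
$$(m,-\id\otimes1):M_1\oplus M_2\longrightarrow M_2\otimes\kappa.$$
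Take $M_2=\kappa$. As $t$ acts on $\kappa$ by zero, $\id\otimes1:\kappa\to\kappa\otimes\kappa$ is the
inclusion of a direct summand with complement $\kappa[1]$. Let $M_1=\kappa[1]$ and let $m$ be the
inclusion of this complement. Then $Z=(M_1,M_2,m)$ satisfies $\Hom(U,Z)=0$. The map $m$ can also be read
as a morphism $M_2^\vee\to M_1^\vee\otimes\kappa$, and for $Z'=(M_2^\vee,M_1^\vee,m)$ the complex
$\Hom(Z',U)$ is computed by the same fibre. \fin

With $P$ as in Lemma \ref{l2}, put
$$E=E_0\otimes_{\QQ}P\otimes_{\QQ}\Perf(\PP^1_{\QQ}).$$
This is a phantom over $R$. Let $\UU\subset E$ be the thick subcategory generated by the objects
$U\boxtimes y$, for $y\in P\otimes\Perf(\PP^1)$. Choose a nonzero object $x\in P$. For $\lambda\in\ZZ$, let
$\OO_\lambda$ be the structure sheaf of the point $\lambda\in\PP^1(\QQ)$, and put
$$Z_\lambda=Z\boxtimes x\boxtimes\OO_\lambda,\qquad Z'_\lambda=Z'\boxtimes x\boxtimes\OO_\lambda.$$
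These are nonzero torsion objects. By the K\"unneth formula,
\begin{equation}\label{e5}
\Hom(\UU,Z_\lambda)=\Hom(Z'_\lambda,\UU)=0,\qquad
Z_\lambda\perp Z_\nu\ \text{ and }\ Z'_\lambda\perp Z'_\nu\quad\text{for }\lambda\neq\nu.
\end{equation}
Translation by $\lambda$ on $\PP^1$ gives an autoequivalence $\tau_\lambda$ of $E$. It preserves $\UU$, and
sends $Z_0$ to $Z_\lambda$ and $Z'_0$ to $Z'_\lambda$.

\begin{lem}\label{l6}
There is a functor $\Phi:E\to E$ with values in $\UU$ such that $\Phi\sim\id$.
\end{lem}

\textit{Proof.} Let $\mathcal{S}\subset\Fun(E,E)$ consist of the functors $F$ such that $F\sim F'$ for some
$F'$ with values in $\UU$. It is a strictly full triangulated subcategory, because $\Fun(E,\UU)[1/t]$ is a
full triangulated subcategory of $\Fun(E,E)[1/t]$. It contains the functors with values in $\UU$ and the
torsion functors. By Lemma \ref{l5} and (S1), these generate $\Fun(E,E)$ as a thick subcategory. Lemma
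\ref{l1} now gives $\id\in\mathcal{S}$. \fin

\subsection{Proof of the theorem}\label{proof}

Apply Proposition \ref{p1} to $(E,\Phi,Z_0)$ and to $(E^{op},\Phi^{op},Z'_0)$. By adding extra indices we
may assume that the same $\ell\geq1$ occurs in both cases. Put
$$I=\{1,\dots,\ell\},\qquad J=\{\ell+1,\dots,2\ell\}.$$
For each $c\in I\cup J$ we define a gluing $D^c$ indexed by $I\cup J$ and a fully faithful functor
$\Psi^c:E\to D^c$. We write $N^c$ for $N_{D^c}$.

For $c\in I$, take the first gluing, compose its components with $\tau_c$, rename its indices as
$\{c\}\cup J$ in order, and add the other elements of $I$ as extra indices. This gives:
\begin{itemize}
\item[$(\mathrm{a}_c)$] $(\Psi^ca)_c\simeq\tau_c\Phi a\in\UU$, $(\Psi^ca)_i\in\langle Z_c\rangle$ for
$i\in J$, and the other components are zero.
\item[$(\mathrm{b}_c)$] $N^c(X,Y)=0$ if $\Hom(X_c,\UU)=0$ and $\Hom(X_i,Z_c)=0$ for all $i\in J$.
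\item[$(\mathrm{c}_c)$] $N^c(X,Y)=0$ if $Y_i\perp Z_c$ for all $i\in J$.
\end{itemize}
For $c\in J$, do the same with the opposite of the second gluing. Its distinguished index is now the last
one, and we rename its indices as $I\cup\{c\}$. This gives:
\begin{itemize}
\item[$(\mathrm{a}_c)$] $(\Psi^ca)_c\simeq\tau_c\Phi a\in\UU$, $(\Psi^ca)_i\in\langle Z'_c\rangle$ for
$i\in I$, and the other components are zero.
\item[$(\mathrm{b}_c)$] $N^c(X,Y)=0$ if $\Hom(\UU,Y_c)=0$ and $\Hom(Z'_c,Y_i)=0$ for all $i\in I$.
\item[$(\mathrm{c}_c)$] $N^c(X,Y)=0$ if $X_i\perp Z'_c$ for all $i\in I$.
\end{itemize}

Let $W$ be the fibre product of all the $D^c$ over $E^{I\cup J}$. It is a gluing, hence saturated. We lift
$\Psi^c$ to a functor $E\to W$, still called $\Psi^c$, by taking $sp\Psi^c$ in each factor $D^j$ with
$j\neq c$.

\begin{lem}\label{l7}
The functors $\Psi^c:E\to W$ are fully faithful, and $\Hom(\Psi^ca,\Psi^db)=0$ for $c>d$.
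\end{lem}

\textit{Proof.} Let $X=\Psi^ca$ and $Y=\Psi^db$ with $c\geq d$. We claim that $N^j(X,Y)=0$ unless $j=c=d$.
All vanishings below come from (\ref{e5}).

Suppose that $j\in I$.
\begin{itemize}
\item If $c\in J$, then $X_j\in\langle Z'_c\rangle$ and $X_i\in\UU$ for $i\in J$, so $(\mathrm{b}_j)$
applies.
\item If $c\in I$ and $c\neq j$, then $X_j=0$ and $X_i\in\langle Z_c\rangle$ for $i\in J$, so
$(\mathrm{b}_j)$ applies.
\item If $c=j$ and $d\neq j$, then $d\in I$ and $Y_i\in\langle Z_d\rangle$ for $i\in J$, so
$(\mathrm{c}_j)$ applies.
\end{itemize}
Suppose that $j\in J$.
\begin{itemize}
\item If $d\in I$, then $Y_j\in\langle Z_d\rangle$ and $Y_i\in\UU$ for $i\in I$, so $(\mathrm{b}_j)$
applies.
\item If $d\in J$ and $d\neq j$, then $Y_j=0$ and $Y_i\in\langle Z'_d\rangle$ for $i\in I$, so
$(\mathrm{b}_j)$ applies.
\item If $d=j$ and $c\neq j$, then $c\in J$ and $X_i\in\langle Z'_c\rangle$ for $i\in I$, so
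$(\mathrm{c}_j)$ applies.
\end{itemize}
This proves the claim.

If $c=d$, the claim and (\ref{e2}) show that $\Hom_W(X,Y)\to\Hom_{D^c}(X,Y)$ is an isomorphism. So the
lifted functor $\Psi^c$ is fully faithful.

If $c>d$, they show that $\Hom_W(X,Y)\simeq\prod_i\Hom(X_i,Y_i)$. When $c$ and $d$ lie in the same group,
for each $i$ either one of $X_i,Y_i$ is zero, or they are orthogonal because $Z_c\perp Z_d$ and
$Z'_c\perp Z'_d$. When $c\in J$ and $d\in I$, we use $\Hom(Z'_c,\UU)=0$ for $i\in I$, and
$\Hom(\UU,Z_d)=0$ for $i\in J$. \fin

By (S2) we obtain a decomposition with $T$ saturated,
\begin{equation}\label{e6}
W=\langle\Psi^1(E),\dots,\Psi^{2\ell}(E),T\rangle.
\end{equation}

\emph{The category $T$ is nonzero.} Let $X=s_1(Z'_0)$. Then $N^j(X,-)=0$ for all $j$, by $(\mathrm{b}_j)$
if $j\in I$ and by $(\mathrm{c}_j)$ if $j\in J$. Thus $\Hom(X,\Psi^ca)\simeq\Hom(Z'_0,(\Psi^ca)_1)$. The
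object $(\Psi^ca)_1$ lies in $\UU$ or in $\langle Z'_c\rangle$, and $c\neq0$. So this complex vanishes, and
$X$ is a nonzero object of $T$.

\emph{The objects of $T$ are torsion.} Let $X\in T$. The objects $Y\in W$ with $\Hom(X,Y)[1/t]=0$ form a
thick subcategory, which contains the torsion objects and all the $\Psi^ca$. Every component of $\Psi^ca$
other than the $c$-th is torsion. By Lemma \ref{l3},
$$\Psi^ca\sim s_c(\tau_c\Phi a)\sim s_c(\tau_ca).$$
So this thick subcategory contains every $s_c(E)$ and equals $W$. In particular $\Hom(X,X)[1/t]=0$.

This proves Theorem \ref{t1}. \fin

\subsection{Projective families}\label{geom}

It remains to prove Theorem \ref{ti2}. We first place $T$ in a category with a full exceptional collection.

\begin{lem}\label{l8}
There is a saturated category $V$ over $R$ with a full exceptional collection, and a second exceptional
collection in $V$ whose orthogonal is equivalent to $T$.
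\end{lem}

\textit{Proof.} Replacing $P$ by $\Perf(S)$ and by $P'$ in the definition of $E$ gives categories $E^+$ and
$E^-$. Both have full exceptional collections, and $E^+=\langle E,E^-\rangle$.

Suppose that a saturated category has a decomposition $C=\langle C_1,\dots,C_r\rangle$ with $C_i\simeq E$.
Let $\pi:C\to E$ be the projection onto this component. By (S3) we can form the saturated category
$\langle C,E^-\rangle$ with bimodule $\Hom_{E^+}(\pi(-),-)$. In it, $E^-$ is completely orthogonal to $C_j$
for $j\neq i$, and $\langle C_i,E^-\rangle\simeq E^+$. So this operation replaces $C_i$ by $E^+$ in the
given decomposition. To any other decomposition of $C$ it appends one component $E^-$.

The category $W$ has two decompositions, the one of Lemma \ref{l3} and (\ref{e6}). Perform the operation
once for each of the $2\ell$ components $E$ of the first, and once for each of the $2\ell$ components $E$
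of the second. The resulting category $V$ has one decomposition into copies of $E^+$ and $E^-$, and another
into copies of $E^+$ and $E^-$ and one copy of $T$. We mutate $T$ to the last position. \fin

The next lemma is due to Orlov over a field \cite{or}, and we follow his method. The vector bundle with
prescribed direct image is as in \cite{es}.

\begin{lem}\label{l9}
Let $V$ be a saturated category over $R$ with a full exceptional collection. There are a tower $\XX$ over
$R$ and a fully faithful functor $V\to\Perf(\XX)$ whose orthogonal has a full exceptional collection.
\end{lem}

\textit{Proof.} We use induction on the length of the collection, starting from $V=0$ and $\XX=\Spec R$.
Write $V=\langle V',e\rangle$ with $e$ exceptional, and embed $V'$ in $\Perf(\XX')$ as in the statement. By
(S2), the functor $\Hom(-,e)$ on $V'$ is represented by some $M\in V'$. After shifting $e$, we may write $M$
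as a complex of vector bundles $M^0\to\dots\to M^n$ on $\XX'$, with $n\geq1$.

Let $q:\XX'\times\PP^n\to\XX'$ be the projection. Let $K^\bullet$ be the Koszul complex on $\PP^n$, so that
$K^0=\OO$ and $K^{-j}$ is a sum of copies of $\OO(-j)$. The terms $M^i\boxtimes K^{-j}$ with
$0\leq j\leq i$ form a subcomplex of $M\boxtimes K^\bullet$. Its $i$-th column has cohomology
$M^i\boxtimes\Omega^i$, placed in total degree $0$. It is therefore quasi-isomorphic to a vector bundle.
Let $\mathcal{E}$ be the direct sum of this bundle and $\OO(-1)^{\oplus2}$. Since $\mathbb{R}q_*$ kills
$\OO(-j)$ for $1\leq j\leq n$, we have $\mathbb{R}q_*\mathcal{E}\simeq M$.

Let $\XX=\PP(\mathcal{E})$, and let $L$ be the tautological line bundle, whose direct image is
$\mathcal{E}$. Pull-back embeds $V'$ in $\Perf(\XX)$. The object $L$ is exceptional, and naturally in
$v\in V'$ we have
$$\Hom(L,v)=0,\qquad\Hom(v,L)\simeq\Hom(v,M)\simeq\Hom(v,e).$$
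By (S3), $\langle V',L\rangle\simeq V$. By the projective bundle formula, $\Perf(\XX)$ is decomposed into
the blocks $\Perf(\XX'\times\PP^n)\otimes L^j$ with $0\leq j<\operatorname{rk}\mathcal{E}$. All of them
have full exceptional collections. By the induction hypothesis and mutation, the collection in the first
block can be chosen to end with that of $V'$. The collection in the second can be chosen to begin with $L$.
So the collection of $V$ is a consecutive part of a full one, and we conclude by mutation. \fin

\textit{Proof of Theorem \ref{ti2}.} Lemmas \ref{l8} and \ref{l9} give a tower over $\QQ[t]$ with an
exceptional collection whose orthogonal is equivalent to $T$. The tower and the finitely many objects of the
collection are defined over some $\ZZ[1/N][t]$. Their $\Hom$ complexes are perfect, so after enlarging $N$
they form an exceptional collection over this ring. By (S2) and (S4), its orthogonal is $\Perf(B)$ for a
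smooth and proper $B$, and its base change to $\QQ[t]$ is $T$. As in the proof of Corollary \ref{c1}, the
support of $B$ is $V(t)$ after enlarging $N$ once more. By (S4), the collection is full on the fibre over
$x$ exactly when $x$ is outside this support. \fin

Finally, we take $N$ to be a common multiple of the integers found for Theorems \ref{ti1} and \ref{ti2}.
Corollary \ref{ci}(2) follows from Theorem \ref{ti2} by the base change $t\mapsto p$.

\end{document}
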